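\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\wcol}{wcol}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tp}{tp}
\DeclareMathOperator{\tops}{tops}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\alt}{alt}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\poly}{poly}
\title{Maintaining Sparse Graphs by Voting: Orientations, Orderings, and First-Order Queries in Almost Constant Time}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the cost of keeping a sparse graph organized while its edges are inserted and deleted. Let $\Lambda(n)=2^{(\log^* n)^3}$, a function that grows more slowly than any fixed iterate of the logarithm. Our upper bounds use a count that resembles the analysis of the voting rule that Morgan, Solomon and Wein designed for dominating sets. We obtain two groups of results.
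\begin{enumerate}
\item We determine the amortized number of flips for dynamic edge orientation to be $2^{\Theta(\log^* n)}$, for a wide range of outdegree bounds starting at $O(\Lambda(n))$ times the arboricity. The lower bound holds offline, on forests, and also for constant outdegree.
\item On every class of bounded expansion, we deterministically maintain a vertex ordering with weak coloring number $O(\Lambda(n))$ in $O(\Lambda(n))$ amortized time. This yields dynamic low-treedepth colorings, and it lets us maintain any fixed first-order query in $O(\Lambda(n))$ amortized time. Dvo\v{r}\'ak and T\r{u}ma asked whether polylogarithmic time is possible.
\end{enumerate}
\end{abstract}

\section{Introduction}

\subsection{Background}
Many algorithms for sparse graphs begin by computing a certificate of sparsity. For graphs of arboricity $\alpha$, the usual certificate is an orientation with small outdegrees. Problems that look further than one hop need a stronger certificate.

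\begin{definition}[\cite{KY03}]
Given a linear order on the vertices, let $W_R(x)$ be the set of vertices $z$ such that some path of length at most $R$ from $x$ to $z$ has $z$ as its highest vertex. The \emph{weak $R$-coloring number} $\wcol_R(G)$ is the minimum over all orders of $\max_x|W_R(x)|$.
\end{definition}

A graph class has \emph{bounded expansion} if $\wcol_R$ is bounded on it for every $R$ \cite{Zhu09}. Planar graphs, graphs of bounded degree, and graphs excluding a minor are examples. On such a class every first-order property can be tested in linear time \cite{DKT13}. Almost linear time suffices on the more general \emph{nowhere dense} classes \cite{GKS17}.

\subsection{Maintaining sparse graphs under updates}

\paragraph{Orientations}
Brodal and Fagerberg \cite{BF99} maintain outdegree $O(\alpha)$ with $O(\log n)$ amortized edge flips. Kowalik \cite{Kow07} obtained $O(1)$ flips for outdegree $O(\alpha\log n)$, and He, Tang and Zeh \cite{HTZ14} interpolated between the two. Three very recent preprints announce sublogarithmic \cite{HW26}, $O(\log\log n)$ \cite{LL26}, and iterated logarithmic \cite{IL26} bounds. We have not consulted their full texts and use nothing from them. Our upper bound for orientations may overlap with \cite{IL26}.

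\paragraph{Orderings and first-order queries}
Dvo\v{r}\'ak and T\r{u}ma \cite{DT13} count copies of a fixed subgraph in a dynamic graph of bounded expansion in polylogarithmic amortized time. They noted that no way of maintaining a low-treedepth coloring was known, and asked about general first-order properties. Grohe and Schweikardt \cite{GS18} list the latter question as open even for planar graphs. Dynamic first-order queries are known for bounded degree \cite{BKS17}, for low degree \cite{Vig20}, and for updates that stay inside a fixed graph \cite{DKT13,Tor20}. In July 2026, Bosek, Nadara, Pilipczuk and Zych-Pawlewicz \cite{BNPZ26} handled distance-$r$ domination and independence, by randomized structures with polylogarithmic update time. They name the general case as the central open question.

\paragraph{Two questions}
\begin{itemize}
\item How many flips does a low-outdegree orientation really need?
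\item Can orderings, and with them all first-order queries, be maintained at a comparable cost?
\end{itemize}

\subsection{Our Contributions}
Throughout, $\Lambda(n)=2^{(\log^* n)^3}$. All our algorithms are deterministic.

\subsubsection*{Orientations}
\begin{theorem}\label{thm:upper}
There is a constant $C$ such that, for every $\Delta\ge C\alpha\Lambda(n)$, an orientation with outdegree $\Delta$ of an initially empty graph of arboricity $\alpha$ can be maintained with $2^{O(\log^* n)}$ amortized flips.
\end{theorem}

\begin{theorem}\label{thm:lower}
There is a constant $C$ with the following property. Let $\Delta\ge1$, and suppose that $j=\log^*n-\log^*(\Delta+\log^*n)-C$ is nonnegative. Then there is a sequence of updates to an initially empty $n$-vertex forest on which every orientation with outdegree $\Delta$, even one chosen offline, makes at least $2^{j-2}$ flips per update on average.
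\end{theorem}

So the answer is $2^{\Theta(\log^*n)}$ whenever $\Delta\ge C\alpha\Lambda(n)$ and $\log^*\Delta\le\frac12\log^*n$. For constant outdegree, $2^{(1-o(1))\log^*n}$ flips are necessary. This is compatible with a bound of $\log^{(i)}n$ for every fixed $i$, but it rules out $O(\log^*n)$.

\subsubsection*{Orderings and first-order queries}
\begin{theorem}\label{thm:order}
Fix $R$, and suppose that $\wcol_R(G)\le c$ at all times, for a given $c$. One can maintain an order in which every set $W_R(x)$ has size $O(c^{O(1)}\Lambda(n))$ and can be listed in time $O(c^{O(1)}\Lambda(n))$. Initialization and $T$ updates take total time $O((n+T)c^{O(1)}\Lambda(n))$. They change the order by moving a vertex to the top at most $n+T$ times.
\end{theorem}

\begin{theorem}\label{thm:fo}
Fix a class $\mathcal C$ of bounded expansion and a first-order formula $\varphi(\bar x)$ on vertex-colored graphs. Let $G$ undergo edge insertions, edge deletions and color changes while staying in $\mathcal C$. After $O(n\Lambda(n))$ preprocessing, one can handle updates in $O(\Lambda(n))$ amortized time, and test $G\models\varphi(\bar a)$ for any given $\bar a$ in $O(\Lambda(n))$ time.
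\end{theorem}

The formula and the class affect only the constant factor. The same proof gives update time $O(n^\varepsilon)$ on nowhere dense classes. Low-treedepth colorings follow in Corollary~\ref{cor:color}.

\paragraph{What remains open}
We do not match Theorem~\ref{thm:lower} at outdegree $O(\alpha)$. The lower bound applies to structures that store an orientation explicitly, as ours do. It is not a lower bound for first-order queries as such.

\subsection{Technical overview}

\paragraph{Voting}
In the dominating set algorithm of Morgan, Solomon and Wein \cite{MSW21}, a chosen vertex does not add its few relevant neighbors to the solution. It votes for them, and a neighbor is added only when its count reaches a threshold. Each chosen vertex casts few votes and each added neighbor needs many. Hence the vertices added in this passive way are no more numerous than the chosen ones.

We prove a similar inequality in the dynamic setting. The active events are the updates. The passive events are \emph{promotions}, which move an overloaded vertex to the top of an order. The difficulty is that promotions cause further promotions, and that no single sparse graph is available for the double count.

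Our solution is to let each promotion vote for a few \emph{moments in time}. We show that two vertices whose promotions alternate $2^{O(\log^*n)}$ times must vote for a common moment. At that moment the graph is sparse, so each vote accounts for few edges. Once the threshold exceeds what a promotion's votes can account for, promotions cannot sustain themselves. The choice of moments uses bit positions in the manner of Cole and Vishkin \cite{CV86}, and a monotonicity argument like that of the stepping-up lemma \cite{EHR65}. It also uses heavy paths \cite{ST83}, grouped by tower-like thresholds as in \cite{AS87}.

\paragraph{The lower bound}
We reinterpret the time axis of a hard instance as depth in a tree, and traverse the tree. Every forced flip then happens once on the way down and once on the way up. Thus one exponentiation doubles the number of flips. A lift of the graph keeps all snapshots acyclic.

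\paragraph{Orderings and queries}
For radius $R$ we apply the voting count to shortcuts of each length up to $R$. These are an acyclic version of the fraternal augmentations used in \cite{DT13}.

For first-order queries, each vertex keeps a few representatives of the vertices just below it and votes for their logical types. Votes beyond a threshold are ignored, so an update has only local effects. Our types are a variant of the rank-preserving local types of \cite{GKS17,GGK20,DMS23,GS26}, and we prove the properties that we need. The counting of types follows \cite{PST18}, and the pruning of representatives follows \cite{DK09}.

\subsection{Organization}
Section~\ref{sec:pre} fixes notation. Sections~\ref{sec:upper} and~\ref{sec:lower} give the upper and lower bounds for orientations. Section~\ref{sec:order} treats orderings, and Section~\ref{sec:fo} treats first-order queries.

\section{Preliminaries}\label{sec:pre}
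The vertex set is fixed and has size $n$. We use the word RAM, and logarithms are binary. To \emph{promote} a vertex is to move it to the top of the current order $\prec$. Vertices are compared by timestamps, which are renumbered after every $n$ promotions. A \emph{window} of a sequence is a contiguous subsequence. Sets of integers are viewed as increasing sequences.

A graph of arboricity $\alpha$ has an orientation with outdegree $\alpha$. On a nowhere dense class, $\wcol_R=O(n^\delta)$ for all fixed $R$ and $\delta>0$ \cite{NO11}. Classes of bounded expansion are nowhere dense, and both notions survive the addition of a universal vertex. We also use the following known fact.

\begin{claim}[\cite{KRS17,PST18}]\label{cl:wide}
For every nowhere dense class and every $\rho$, there are a constant $s$ and a polynomial $N$ such that the following holds. For every graph $G$ in the class and every set $Y$ of at least $N(m)$ vertices, there is a set $S$ with $|S|\le s$ such that some $m$ vertices of $Y\setminus S$ are pairwise at distance more than $\rho$ in $G-S$.
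\end{claim}

\section{Orientations with $2^{O(\log^*n)}$ flips}\label{sec:upper}
This section proves Theorem~\ref{thm:upper}, together with the counting claim on which the later upper bounds rest.

\subsection{Algorithm}
Keep a linear order, and direct each edge towards its higher endpoint. While some vertex has outdegree more than $\Delta$, promote it, which flips all its outgoing edges. This is the reset rule of \cite{BF99}, with a particular direction for new edges.

\subsection{Analysis}
For sets of integers $A,B$, let $\alt(A,B)$ be the largest number of disjoint intervals that each meet both sets. Think of $A$ as the times at which a vertex is promoted, and of the set $H(A)$ below as the moments for which it votes. The votes appear only in the analysis.

\begin{claim}\label{cl:vote}
There are $\kappa=2^{O(\log^*n)}$ and $\lambda=2^{O((\log^*n)^2\log\log^*n)}$, and a set $H(A)\subseteq[n]$ for every $A\subseteq[n]$, such that $|H(A)|\le\lambda|A|$ and the following holds. If $J$ is an interval with $\alt(A\cap J,B\cap J)\ge\kappa$, then $H(A)\cap H(B)\cap J\ne\emptyset$.
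\end{claim}

Every fixed power of $\kappa\lambda$ is $O(\Lambda(n))$. We first show how the claim is used.

\subsubsection{Counting flips}
\begin{claim}\label{cl:flips}
Consider any sequence of edge insertions, edge deletions and promotions, starting from an empty graph, with $I$ insertions and $P$ promotions. Suppose that at each promotion the graph has some orientation with outdegree $a$. Count a flip for an edge whenever its lower endpoint is promoted. Then the number of flips is at most $2\kappa I+2\kappa a(\lambda+1)P$.
\end{claim}
\begin{proof}
Cut the sequence into epochs of $n$ promotions. Treat an edge that survives into a new epoch as newly inserted. This adds at most $an$ insertions per completed epoch, and so at most $aP$ in total.

Number the promotions of an epoch by $[n]$, and let $A_v$ be the set of those that promote $v$. Between its insertion and its deletion, an edge $uv$ is flipped alternately by $u$ and by $v$. By Claim~\ref{cl:vote}, any $2\kappa$ consecutive flips span a moment of $H(A_u)\cap H(A_v)$. So the edge has at most $2\kappa(1+t)$ flips, where $t$ is the number of common moments at which it is present.

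For each such moment $\tau$, charge the edge to the vote $(v,\tau)$, where $v$ is its tail in a fixed orientation with outdegree $a$ of the graph at time $\tau$. Each vote is charged at most $a$ times, and all epochs together have at most $\lambda P$ votes.
\end{proof}

Each promotion of the algorithm flips more than $\Delta$ edges. If $\Delta\ge4\kappa\alpha(\lambda+1)$, then the second term in Claim~\ref{cl:flips} is at most half of the number of flips. So at every point of the execution there have been at most $4\kappa I$ flips. This proves Theorem~\ref{thm:upper}. The rest of the section proves Claim~\ref{cl:vote}.

\subsubsection{Tracks and words}
Let $n_0=n$ and $n_{\ell+1}=\lfloor\log n_\ell\rfloor+1$. Fix $h\ge1$ with $n_h\le2$ and $h=O(\log^*n)$. For each string $\sigma$ of at most $h$ signs $+,-$, we define subsets of $[n]$ called \emph{$\sigma$-tracks}, and a coordinate $\chi_\sigma:[n]\to[n_{|\sigma|}]$. The invariant is that $\chi_\sigma$ either increases by one at each step of every $\sigma$-track, or decreases by one at each step of every $\sigma$-track.

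For the empty string, the tracks are the intervals and $\chi(t)=t$. Given $\sigma$, the \emph{priority} of $t$ is the largest $i$ such that $2^i$ divides $\chi_\sigma(t)$. By the invariant, each $\sigma$-track has a unique element of largest priority, its \emph{top}. Let $\rec_+(U)$ consist of the elements of $U$ whose priority exceeds that of all earlier elements of $U$. Define $\rec_-(U)$ in the same way with later elements. For a sign $s$, the $\sigma s$-tracks are the sets $\rec_s(U)$, where $U$ is a $\sigma$-track.

To define $\chi_{\sigma s}$, scan a $\sigma$-track forwards if $s=+$ and backwards if $s=-$. Let $b=n_{|\sigma|+1}$, and let $x$ be whichever of $\chi_\sigma$ and $2^b-\chi_\sigma$ decreases during the scan. Both are divisible by the same powers of two. Passing from one element of $\rec_s(U)$ to the next erases the lowest binary one of $x$. So we let $\chi_{\sigma s}$ be the number of binary ones of $x$, and the invariant holds.

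The part of $\rec_s(U)$ from $p$ to $q$ equals $\rec_s(U\cap[p,q])$. By induction, windows of $\sigma$-tracks are $\sigma$-tracks, and a $\sigma$-track is determined by its two ends.

A \emph{$\sigma$-word} is a nonempty subset $X$ of a $\sigma$-track. Consecutive elements $p<q$ of $X$ define a \emph{gap}, which is the track from $p$ to $q$ with $p$ removed. Let $\tops(X)$ be the set of tops of the gaps, and put $X^s=\rec_s(\tops(X))$. The set $X^s$ is contained in $\rec_s$ of the union of the gaps, so it is empty or a $\sigma s$-word.

\begin{claim}\label{cl:step}
Let $|\sigma|<h$. Let $X,Y$ lie in a $\sigma$-track $U$, with $\tops(X)\cap\tops(Y)=\emptyset$ and $a=\alt(X,Y)>4$. Then there are a sign $s$, windows $X_1,Y_1$ of $X,Y$, and windows $X_2,Y_2$ of $X_1^s,Y_1^s$, such that $X_2,Y_2$ lie in a common $\sigma s$-track inside $U$ and $\alt(X_2,Y_2)\ge a/4-1$.
\end{claim}
\begin{proof}
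Split $U$ into $a$ consecutive blocks, each meeting both words, and let $y_j$ be the top of block $j$. Adjacent tops have different priorities. Suppose that $y_j$ has higher priority than both $y_{j-1}$ and $y_{j+1}$. The gap of $X$ containing $y_j$ lies within these three blocks, so $y_j\in\tops(X)$. Likewise $y_j\in\tops(Y)$, a contradiction. Hence the priorities first decrease and then increase, and they are monotone on some $b\ge a/2$ consecutive blocks.

Suppose that they increase there; the other case is symmetric, with $s=-$. Renumber these blocks $1,\dots,b$, call their union $U'$, and put $X_1=X\cap U'$. For $2\le j<b$, consider the gap of $X_1$ containing $y_j$. The priority of $y_j$ exceeds that of everything earlier in $U'$. So the top of this gap is not earlier than $y_j$, lies in block $j$ or $j+1$, and belongs to $X_1^+$.

Let $X_2$ be the part of $X_1^+$ from time $y_2$ onwards. It is contained in $\rec_+(U')$. Define $Y_1$ and $Y_2$ likewise. The pairs of blocks $(2,3),(4,5),\dots$ show that $\alt(X_2,Y_2)\ge\lfloor(b-1)/2\rfloor$.
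\end{proof}

\subsubsection{Choosing the votes}
A set could afford to vote for the tops of all its words if it had few of them. It has too many, so we select a library of words from which the others can be assembled. Fix a nonempty set $A$; for the empty set put $H(\emptyset)=\emptyset$.

Let $e=4(h+1)^2$, $w_1=e^2$ and $w_{g+1}=2^{\lfloor\sqrt{w_g}\rfloor}$. Put $M_0=1$ and $M_g=2^{w_g}$. A number in $[M_{g-1},M_g)$ has \emph{tier} $g$. The numbers up to $n$ occupy $g^*=O(\log^*n)$ tiers. Also $w_g^e\le M_{g-1}$ for $g\ge2$.

\paragraph{Plain words}
For a $\sigma$-word $X$, let $F^+(X)$ be the forest on $\tops(X)$ in which the parent of a node is the nearest later node of higher priority. Define $F^-(X)$ with earlier nodes. For each window $Y$ of $X$, the set $Y^s$ is an upward path of $F^s(X)$, and all upward paths arise in this way.

Decompose each forest into heavy paths, by joining every non-leaf to a child with the largest subtree. The \emph{mass} of a heavy path is the size of the subtree of its highest node. Masses more than double from one heavy path to the next along an upward path.

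The set $A$ is a \emph{plain} word of mass $|A|$. If $X$ is a plain $\sigma$-word with $|\sigma|<h$, then the heavy paths of $F^s(X)$ are plain $\sigma s$-words. The tier of a plain word is the tier of its mass. We note three facts.
\begin{itemize}
\item If $X$ has tier $g$, then the heavy paths of $F^s(X)$ have tier at most $g$. Any upward path meets at most $w_g$ heavy paths of tier at most $g$.
\item For each $\sigma$, the plain $\sigma$-words have total size at most $|A|$.
\item For each $\sigma$, at most $2|A|/M_{g-1}$ plain $\sigma$-words have tier $g$. Indeed, heavy paths with masses in the same range $[2^i,2^{i+1})$ have disjoint subtrees.
\end{itemize}

\paragraph{The library}
A library word of tier $g$ comes with a partition into consecutive \emph{pieces}. Each piece is a single point or a window of a plain word of tier at most $g$. A gap between two pieces is a \emph{joint}. The library consists of the following words.
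\begin{enumerate}
\item The word $A$, as a single piece.
\item For each heavy path $Q$ of tier $g$, its \emph{seed}. This is the path that starts at the bottom of $Q$ and goes up for as long as it stays on heavy paths of tier $g$. It has tier $g$ and at most $w_g$ pieces.
\item For each library $\sigma$-word $X$ of tier $g$ with $|\sigma|<h$ and pieces $X_1,\dots,X_t$, its \emph{offspring}, also of tier $g$. These are the words $(X\cap[\max X_j,n])^+$ for $j<t$ and $(X\cap[1,\min X_j])^-$ for $j>1$.
\end{enumerate}
The part of an offspring that lies in $\tops(X_i)$ is a window of $X_i^s$. It therefore splits into at most $w_g$ windows of plain words. Counting also the tops of joints, an offspring has at most $t(w_g+1)$ pieces.

Define $H(A)$ as the union of $\tops(X)$ over all library words $X$.

\begin{claim}
$|H(A)|\le2^{O(h^2\log h)}|A|$.
\end{claim}
\begin{proof}
Gaps inside pieces are gaps of plain words, and these contribute at most $2^{h+1}|A|$ tops. A seed of tier $g$ and all its descendants have at most $u=(w_g+1)^{h+1}$ pieces each, and at most $2u$ offspring each. Together they have at most $u(h+1)(2u)^h\le w_g^e$ joints. So the number of joints in the library is at most
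\[2^{h+1}\sum_{g\le g^*}\frac{2|A|}{M_{g-1}}\,w_g^e\le2^{h+2}|A|\,(w_1^e+g^*).\qedhere\]
\end{proof}

\begin{claim}\label{cl:cover}
Let $X'$ be a window of a library $\sigma$-word $X$ of tier $g$, where $|\sigma|<h$. Then $X'^s$ is a union of windows of library $\sigma s$-words. At most two of them belong to each tier, and none to a tier above $g$.
\end{claim}
\begin{proof}
Take $s=+$; the other sign is symmetric. Let $X_j$ be the piece containing $\min X'$, and let $Y=X'\cap X_j$. The word $X'^+$ begins with $Y^+$, which is empty or an upward path in the forest of a plain word of tier at most $g$. The part of this path in each tier is a window of a seed.

If $X'\ne Y$, the rest of $X'^+$ lies in the offspring $(X\cap[\max X_j,n])^+$. It consists of the elements that are at most $\max X'$ and have higher priority than all of $\tops(Y)$. These form a window.
\end{proof}

\begin{proof}[Proof of Claim~\ref{cl:vote}]
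Suppose that $H(A)\cap H(B)\cap J=\emptyset$. Let $X,Y$ be windows of $\sigma$-words from the libraries of $A,B$, of tiers $g,g'$, that lie in a common $\sigma$-track inside $J$. We show by downward induction on $|\sigma|$ that
\[\alt(X,Y)\le66^{h-|\sigma|}\,2^{g+g'}.\]
If $|\sigma|=h$, the track has at most two elements. Otherwise we may assume $\alt(X,Y)>4$. The sets $\tops(X)$ and $\tops(Y)$ are disjoint, so Claim~\ref{cl:step} gives $X_2,Y_2$. Split both by Claim~\ref{cl:cover}. Every interval counted by $\alt(X_2,Y_2)$ meets some pair of the resulting windows. Summing the inductive bound over these pairs gives
\[\alt(X,Y)/4-1\le\alt(X_2,Y_2)\le16\cdot66^{h-|\sigma|-1}\,2^{g+g'},\]
which completes the induction. Now take $X=A\cap J$, $Y=B\cap J$ and $\kappa=66^h4^{g^*}+1$.
\end{proof}

\section{A matching lower bound on forests}\label{sec:lower}
We now prove Theorem~\ref{thm:lower}.

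\subsection{Construction}
A \emph{system of order $j$} consists of a graph $(V,E)$, a time range $[m]$, and a set $K(v)\subseteq[m]$ of $2^j$ \emph{checkpoints} for each vertex. An edge $uv$ is \emph{alive} from the first to the last time in $K(u)\cup K(v)$. We require two properties.
\begin{enumerate}
\item For every edge $uv$, the sets $K(u)$ and $K(v)$ are disjoint. Their union, read in order, switches between them $2^j$ times.
\item At every time, the alive edges form a forest.
\end{enumerate}

\paragraph{Order zero}
For $d\ge3$, let $V=[m]$ with $m=3^d$, and let $K(x)=\{x\}$. Join $x$ to $x+3^i$ for $0\le i<d$ whenever both are in $V$. Then $|E|\ge(d-1)|V|$.

At time $\tau$, direct each alive edge away from its endpoint farther from $\tau$. For an edge of length $3^i$, that endpoint is at a distance in $(3^i/2,3^i]$ from $\tau$. These ranges are disjoint, so all outdegrees are at most one. Distances from $\tau$ decrease along edges, so the alive edges form a forest.

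\paragraph{From order $j$ to order $j+1$}
Let $\Gamma=\mathbb Z_2^E$, with unit vectors $\gamma_e$ for $e\in E$. Consider the tree of all strings over $\Gamma$ of length at most $m$. The new times are the steps at which a depth-first traversal enters or leaves a non-root node.

The new vertices are the pairs $(v,w)\in V\times\Gamma^m$. The checkpoints of $(v,w)$ are the entry and exit times of the prefixes of $w$ whose lengths are in $K(v)$. Write $\mu(v)=\max K(v)$. For each edge $e=vu$ with $\mu(v)<\mu(u)$ and each $w$, join $(v,w)$ to $(u,w')$, where $w'$ is $w$ with $\gamma_e$ added to coordinate $\mu(v)+1$. The copies of $e$ form a perfect matching between the copies of its endpoints. In particular, $|E|/|V|$ is unchanged.

\subsection{Analysis}
\begin{claim}
The construction gives a system of order $j+1$.
\end{claim}
\begin{proof}
For a new edge, $w$ and $w'$ agree up to coordinate $\mu(v)$. So all its checkpoints belong to distinct prefixes of $w'$. The entry times repeat the old pattern, and the exit times repeat it in reverse. This gives the first property.

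Consider the time at which a node $z$ is entered or left. Define the \emph{level} of $(v,w)$ as the minimum of $\mu(v)$ and the length of the common prefix of $w$ and $z$. Take an alive copy $(v,w)(u,w')$ of $e$, where $\mu(v)<\mu(u)$. Both its ends have level at least $\min(K(u)\cup K(v))$. There are two cases.
\begin{itemize}
\item If $w'$ and $z$ agree on a prefix of length at most $\mu(v)$, then both ends have the same level $s\le\mu(v)$. The edge $e$ is alive at time $s$ in the old system. Call the copy \emph{flat}.
\item Otherwise $(v,w)$ has level $s=\mu(v)$, the other end has a greater level, and $w_{s+1}+\gamma_e=z_{s+1}$. Say that the copy \emph{rises} from $(v,w)$.
\end{itemize}
A component of flat edges at level $s$ projects into the old forest at time $s$, and the projection is injective on the edges at each vertex. Hence the component is a tree and projects injectively.

Suppose that two different edges rise from this component: a copy of $e$ from $(v,w)$ and a copy of $\tilde e$ from $(\tilde v,\tilde w)$. By injectivity, $e\ne\tilde e$, and no flat edge of the component is a copy of $e$. So $w_{s+1}+\tilde w_{s+1}$ is a sum of vectors $\gamma_f$ with $f\ne e$. This contradicts $w_{s+1}+\gamma_e=\tilde w_{s+1}+\gamma_{\tilde e}$.

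Thus at most one edge rises from each component. A cycle would need two edges rising from a component of the least level that it visits, so there is none.
\end{proof}

Build a system of order $j$ with $d=2^{j+1}\Delta+1$. Turn it into an update sequence by deleting expired edges and then inserting new ones between consecutive times. The graph is always a forest, and there are $2|E|$ updates.

Call an edge \emph{spoiled} if it is directed out of an endpoint at one of that endpoint's checkpoints. At most $2^j\Delta|V|\le|E|/2$ edges are spoiled. Every other edge is flipped at least $2^j$ times, by the first property. This gives $2^{j-2}$ flips per update.

It remains to bound the size $S=\max(|V|,|E|,m)$. One step gives $S'\le4S\cdot2^{S^2}$, and so $S'^3\le2^{S^3}$. Initially $S\le d3^d$, so $\log^*(S^3)\le\log^*(\Delta+\log^*n)+O(1)$. For a large enough constant $C$, the final system therefore has at most $n$ vertices. Padding it with isolated vertices proves Theorem~\ref{thm:lower}.

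\section{Weak coloring orders in almost constant time}\label{sec:order}
This section proves Theorem~\ref{thm:order}.

\subsection{Algorithm}
A \emph{link} is a pair $(\{u,v\},\ell)$ with $u\ne v$ and \emph{length} $\ell\in[R]$. Its \emph{owner} is the lower of $u,v$. Each vertex stores a list of \emph{accepted} links that it owns. Links receive \emph{certificates} in two ways.
\begin{itemize}
\item Each edge $uv$ is a certificate for $(\{u,v\},1)$.
\item Two accepted links $(\{z,u\},\ell_1)$ and $(\{z,v\},\ell_2)$ owned by $z$, with $u\ne v$ and $\ell_1+\ell_2\le R$, form a certificate for $(\{u,v\},\ell_1+\ell_2)$.
\end{itemize}
A link is \emph{alive} if it has a certificate. Certificates are kept in \emph{bundles}, which are nonempty doubly linked lists of certificates for the same link. Each accepted link holds one bundle, and all other bundles wait in a queue. A new certificate enters the queue as a bundle by itself.

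When an edge is deleted, or an accepted link is \emph{revoked}, the certificates that use it are destroyed at once. An accepted link whose bundle becomes empty is revoked in turn.

Define thresholds by
\[b_\ell=2+\sum_{j<\ell}(D_j+1),\qquad D_\ell=8R\kappa\lambda c\,b_\ell^{\ell+1}.\]
All of them are $(c\kappa\lambda)^{O(1)}$. We start with an arbitrary order and with all edges in the queue. Then, and after each update, we repeat the following until the queue is empty.
\begin{enumerate}
\item Remove a bundle from the queue. Let $u$ be the owner of its link, and $\ell$ the length.
\item If the link is already accepted, concatenate the two bundles. Otherwise accept it and create the resulting certificates.
\item If $u$ now owns more than $D_\ell$ accepted links of length $\ell$, revoke all the accepted links that it owns, return their bundles to the queue, and promote $u$.
\end{enumerate}
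The owner of a link never changes while the link is accepted. At all times, each vertex owns at most $b_\ell-2$ accepted links shorter than $\ell$. An \emph{upward step} goes from the owner of an accepted link to its other endpoint.

\subsection{Analysis}
\begin{claim}\label{cl:links}
\leavevmode
\begin{enumerate}
\item Each alive link $(\{u,v\},\ell)$ has a $u$--$v$ walk of length $\ell$ whose inner vertices are below $u$ and $v$. From each inner vertex, both $u$ and $v$ are reachable by fewer than $\ell$ upward steps along links shorter than $\ell$.
\item When the queue is empty, every path of length $\ell\in[R]$ whose inner vertices are below both its ends gives an accepted link of length $\ell$.
\item The alive links of length $\ell$ have an orientation with outdegree at most $c\,b_\ell^\ell$.
\end{enumerate}
\end{claim}
\begin{proof}
For item 1, concatenate the walks of the two links in a certificate, and use induction. For item 2, split the path at its highest inner vertex, and use induction.

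For item 3, take an order witnessing $\wcol_R(G)\le c$. For each link, let $z$ be the highest vertex of its walk in that order. Name the ends so that $z\ne u$, and direct the link from $u$ to $v$. Given $u$, there are at most $c$ choices for $z$. Given $z$, item 1 leaves at most $b_\ell^\ell$ choices for $v$.
\end{proof}

The next claim is the analogue of the inequality between passive and active vertices in \cite{MSW21}.

\begin{claim}
At any point during the first $T$ updates, the number $P$ of promotions is at most $n+T$.
\end{claim}
\begin{proof}
Fix $\ell$, write $b=b_\ell$, and call links shorter than $\ell$ \emph{short}. A deletion or a promotion directly revokes at most $b$ short links. Each revocation directly causes at most $b$ revocations of short links, all of greater length. So there are at most $b^\ell(T+P)$ revocations of short links, and at most $b^\ell(T+P)+nb$ acceptances of short links.

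Each such acceptance creates at most $b$ certificates of length $\ell$. For $\ell=1$ there are at most $cn+T$ certificates in all. In either case, links of length $\ell$ become alive at most $c\,b^{\ell+1}(n+T+P)$ times.

Apply Claim~\ref{cl:flips} to the graph of alive links of length $\ell$, with $a=c\,b^\ell$. This graph has at most $4\kapp a\lambda c\,b^{\ell+1}(n+T+P)$ flips. Every promotion caused by the threshold $D_\ell$ makes more than $D_\ell$ of them. So at most $(n+T+P)/(2R)$ promotions are caused by $D_\ell$. Summing over $\ell$ gives $P\le(n+T+P)/2$.
\end{proof}

In particular, the loop terminates. The same count bounds the numbers of certificates, acceptances and revocations by $(n+T)(c\kappa\lambda)^{O(1)}$, and each takes time $(c\kappa\lambda)^{O(1)}$.

Finally, split a path at its successive maxima. Claim~\ref{cl:links} then shows that $z\in W_R(x)$ exactly when $z$ is reachable from $x$ by upward steps of total length at most $R$. The least such total is the distance from $x$ to $z$ among the vertices $\preceq z$. So $W_R(x)$ has at most $b_{R+1}^{R+1}$ elements, and it can be listed together with these distances in time $(c\kappa\lambda)^{O(1)}$. This proves Theorem~\ref{thm:order}.

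\begin{corollary}\label{cor:color}
Fix $p$ and a class of bounded expansion. In $O(\Lambda(n))$ amortized time per update, one can maintain an implicit coloring with $O(\Lambda(n))$ colors in which any $p$ color classes induce a graph of treedepth at most $p$. The color of a vertex can be computed in time $O(2^{(\log^*n)^4})$.
\end{corollary}
\begin{proof}
Take $R=2^p$. By \cite{Zhu09}, it suffices that each $x$ differ in color from the rest of $W_R(x)$. Linial's algorithm \cite{Lin92} properly colors a digraph of outdegree $\Delta$ with $O(\Delta^2)$ colors in $O(\log^*n)$ rounds, and each vertex reads only its out-neighbors. Simulating it at one vertex takes time $\Delta^{O(\log^*n)}$, and here $\Delta=(\kappa\lambda)^{O(1)}$.
\end{proof}

\section{First-order queries in almost constant time}\label{sec:fo}
We now prove Theorem~\ref{thm:fo}. Add a universal vertex of a fresh color, and restrict the quantifiers of $\varphi$ to the other vertices. Let $k$ exceed the number of free variables of $\varphi$ plus its quantifier rank. Put
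\[\rho_q=(8k)^q,\qquad r=2\rho_k,\qquad R=4r.\]
Run the algorithm of Section~\ref{sec:order} with this $R$. Write $W=W_R$, and let $\Delta$ bound $|W(x)|$. The polynomials hidden in $\poly(\Delta)$ depend only on $\mathcal C$ and $\varphi$.

\subsection{Local types}
For $L\subseteq V$, let $\dist_L$ be the distance in $G[L]$. It is infinite if either argument is outside $L$. The \emph{label} at $L$ of a vertex outside $L$ is its name. The label of $a\in L$ consists of its colors and its \emph{profile}. The profile lists each $u\notin L$ that is reachable from $a$ by a path of length at most $r$ with all other vertices in $L$, together with the least length of such a path.

\begin{definition}
For $|\bar a|+q\le k$, the \emph{type} $\tp_q^L(\bar a)$ consists of the labels of the entries, the distances $\dist_L(a_i,a_j)$ that are at most $2\rho_q$, and, if $q\ge1$, the set
\[\{\tp_{q-1}^L(\bar ab):\dist_L(a_i,b)\le\rho_q\}\]
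for each index $i$. The \emph{support} of a type is the set of vertex names occurring in it.
\end{definition}

\begin{claim}\label{cl:basic}
Let $L\subseteq L'$ and $y\in L$.
\begin{enumerate}
\item A type determines the types of all subtuples, at the same and at lower ranks.
\item In a fixed graph, the label of $a$ at $L$ determines its label at $L'$. The labels of $a$ and $b$ at $L$ determine the least length, if at most $r$, of an $a$--$b$ walk in $G[L']$ that visits a vertex outside $L$.
\item The type $\tp_q^L(y)$ depends only on the ball of radius $2r$ around $y$ in $G[L]$, with the colors and neighborhoods of its vertices. Each vertex of its support is reachable from $y$ by a path of length at most $2r$ with all other vertices in $L$.
\item If this support is disjoint from $L'$, then $y$ has the same type and the same ball of radius $r$ at $L$ and at $L'$.
\end{enumerate}
\end{claim}
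\begin{proof}
Item 1 follows by induction on the rank. For item 2, cut a walk at its first and last vertices outside $L$. For item 3, note that the vertices added in the recursion, and the paths realizing the recorded distances, stay within distance $2\rho_q\le r$ of $y$. Profiles look $r$ steps further. Under the hypothesis of item 4, no vertex visited by the recursion has a member of $L'$ in its profile, so its label and its ball of radius $r$ do not change.
\end{proof}

\begin{claim}\label{cl:types}
Suppose that $\tp_q^L(\bar a)=\tp_q^L(\bar a')$.
\begin{enumerate}
\item \emph{(Composition)} If $\tp_q^L(\bar d)=\tp_q^L(\bar d')$, and $\dist_L(\bar a,\bar d)$ and $\dist_L(\bar a',\bar d')$ both exceed $2\rho_q$, then $\tp_q^L(\bar a\bar d)=\tp_q^L(\bar a'\bar d')$.
\item \emph{(Extension)} If $q\ge1$, then for every $b\in V$ there is $b'$ with $\tp_{q-1}^L(\bar ab)=\tp_{q-1}^L(\bar a'b')$.
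\item \emph{(Monotonicity)} $\tp_q^{L'}(\bar a)=\tp_q^{L'}(\bar a')$ for every $L'\supseteq L$.
\end{enumerate}
\end{claim}
\begin{proof}
For composition, use induction on $q$. Answer a vertex $b$ within $\rho_q$ of $a_i$ by a vertex $b'$ within $\rho_q$ of $a'_i$ that gives the same type of rank $q-1$. The extended tuples are at distance more than $\rho_q\ge2\rho_{q-1}$ from $\bar d$ and $\bar d'$ respectively, so the induction applies. A vertex near $\bar d$ is answered in the same way.

For extension, put $s=2\rho_{q-1}$; all distances in this paragraph are in $G[L]$. If $b\notin L$, take $b'=b$ and compose. If $b$ is within $\rho_q$ of $\bar a$, the definition supplies $b'$. Otherwise let $\tau=\tp_{q-1}^L(b)$. If some vertex of type $\tau$ is at distance more than $s$ from $\bar a'$, take it and compose.

Suppose that there is no such vertex. Let $I$ be the set of indices $i$ for which a vertex of type $\tau$ is within $s$ of $a_i$. The tuple $\bar a'$ gives the same set $I$. Then $b$, and each $a_i$ with $i\in I$, is within $2s$ of some $a'_j$ with $j\in I$. Let $f(D)$ be the largest number of entries indexed by $I$ that are pairwise more than $D$ apart. For $D\le\rho_q$, it is the same for both tuples.

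Suppose $D+4s\le\rho_q$. Take $f(D+4s)$ entries of $\bar a$ that are pairwise more than $D+4s$ apart, add $b$, and move each of these vertices to a nearby $a'_j$. This shows that $f(D)\ge f(D+4s)+1$. Since $4ks=\rho_q$, we get $f(0)\ge k>|\bar a|$, which is impossible.

For monotonicity, use induction on $q$. Labels and recorded distances at $L'$ agree by Claim~\ref{cl:basic}(2). Let $\dist_{L'}(a_i,b)\le\rho_q$. If also $\dist_L(a_i,b)\le\rho_q$, take $b'$ from the definition of the type. Otherwise take $b'$ by extension. In the latter case the short path from $a_i$ to $b$ leaves $L$, so Claim~\ref{cl:basic}(2) gives $\dist_{L'}(a_i',b')\le\rho_q$. In both cases the induction applies to $\bar ab$ and $\bar a'b'$.
\end{proof}

By extension, tuples with equal types of rank $q$ at $V$ satisfy the same formulas of quantifier rank $q$.

Fix a rank $q<k$. For a vertex set $Z$, say that $y'$ \emph{replaces $y$ at $L$ against $Z$} if the two vertices have the same type at $L$, and both are at $\dist_L$ more than $r$ from $Z$. By monotonicity and Claim~\ref{cl:basic}(2), we then have
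\begin{equation}\label{eq:inherit}
\text{at every $L'\supseteq L$, the vertices $y,y'$ have the same type, and the same distances up to $r$ to each $x\in Z$.}
\end{equation}

\subsection{Algorithm}
Let $L(v)=\{u:u\prec v\}$ and $L[v]=L(v)\cup\{v\}$. Define
\[X_q(v)=\{y\preceq v: v\text{ is in the support of }\tp_q^{L(v)}(y)\}.\]
This set contains $v$, and it lies within distance $2r$ of $v$ in $G[L[v]]$. It is never stored.

\begin{definition}
A set $Y\subseteq X_q(v)$ is \emph{representative} if the following holds. Whenever $y\in X_q(v)$, $|Z|\le k$ and $\dist_{L(v)}(y,Z)>r$, some member of $Y$ replaces $y$ at $L(v)$ against $Z$.
\end{definition}

For each $v$ and each $q<k$, we store a representative set $\Rep_q(v)$. It necessarily contains $v$.

\paragraph{Votes}
A vertex $u$ casts one vote for each type $\tp_q^{L[u]}(y)$, $y\in\Rep_q(u)$, that has nonempty support. The voters for a type $\tau$ are kept in a list, which is stored at the lowest vertex $v$ of the support of $\tau$. By Claim~\ref{cl:basic}(3,4), $\tau$ is also the type of $y$ at $L(v)$, we have $y\in X_q(v)$, and $u$ owns a link to $v$.

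\paragraph{Refreshing $\Rep_q(v)$}
From each list of rank $q$ at $v$, select $k\Delta+1$ voters, or all of them if there are fewer. The \emph{pool} consists of $v$ and, for each voter $u$ selected for a type $\tau$, the members of $\Rep_q(u)$ of type $\tau$ at $L[u]$.

A \emph{crowd} is a set of $k+2$ vertices $y_0,\dots,y_{k+1}\in L(v)$ that have the same type at $L(v)$ and satisfy the following condition. If $z\in L(v)$ lies in two of the sets $W(y_i)$, then the distances $\dist_{L(v)}(z,y_i)$ are all equal or all greater than $r$. While the pool contains a crowd, delete one member of that crowd. What remains is $\Rep_q(v)$. The vertex $v$ then casts its votes.

\paragraph{Updates}
First update the order. Let $U$ consist of the promoted vertices, together with the endpoints of the updated edge or the recolored vertex. A vertex is \emph{affected} if it lies in $W(x)$ for some $x\in U$, with $W$ taken \emph{before} the update. We find these vertices using an undo log.

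Withdraw the votes of all affected vertices. Move each remaining list at a promoted vertex to the new lowest vertex of its support. Then, for $q=0,\dots,k-1$ in turn, refresh $\Rep_q$ at all affected vertices. Do this in a topological order of the new links among them, owners first. At initialization, every vertex is affected.

\subsection{Analysis}
\subsubsection{Correctness}
\begin{claim}\label{cl:cand}
Let $L$ be an initial segment of the order, let $|\bar a|+1+q\le k$, and let $\dist_L(a_i,b)\le r$. Then there is $b'$ in $\bigcup_j\bigcup_{v\in W(a_j)}\Rep_q(v)$ with $\tp_q^L(\bar ab')=\tp_q^L(\bar ab)$ and $\dist_L(a_i,b')=\dist_L(a_i,b)$.
\end{claim}
\begin{proof}
Let $v$ be the lowest vertex with $\dist_{L[v]}(b,\bar a)\le r$. A witnessing path passes through $v$. So $v\in L$, $v\in W(a_j)$ for some $j$, and $b\in X_q(v)$. Since $\dist_{L(v)}(b,\bar a)>r$, some $b'\in\Rep_q(v)$ replaces $b$ at $L(v)$ against $\bar a$. Composition at $L(v)$, monotonicity and~\eqref{eq:inherit} finish the proof.
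\end{proof}

\begin{claim}
If the sets and votes of rank $q$ of all vertices that own a link to $v$ are up to date, then the refreshed set $\Rep_q(v)$ is representative.
\end{claim}
\begin{proof}
We first show that the pool is representative. Let $y\in X_q(v)\setminus\{v\}$ have type $\tau$ at $L(v)$, and let $\dist_{L(v)}(y,Z)>r$. Let $u$ be the highest vertex below $v$ with $y\in X_q(u)$. It exists because $y\in X_q(y)$.

The support of $\tp_q^{L[u]}(y)$ avoids $L(v)$. Otherwise its lowest vertex $u'$ would have $y\in X_q(u')$ by Claim~\ref{cl:basic}(4), contrary to the choice of $u$. Hence this type equals $\tau$, the lowest vertex of its support is $v$, and $u$ owns a link to $v$.

Some $y_1\in\Rep_q(u)$ replaces $y$ at $L(u)$ against $Z$. By~\eqref{eq:inherit}, it also does so at $L[u]$ and at $L(v)$. So $u$ votes for $\tau$, and if $u$ is selected then $y_1$ is in the pool.

Otherwise $k\Delta+1$ other voters are selected. One of them, $u'$, lies outside $\bigcup_{x\in Z}W(x)$. It contributes a vertex $y'$ of type $\tau$. By Claim~\ref{cl:basic}(4), the ball of radius $r$ around $y'$ in $G[L(v)]$ lies in $G[L[u']]$. Also $y'$ is within $2r$ of $u'$ in $G[L[u']]$. If the ball contained some $x\in Z$, we would have $u'\in W(x)$. So $y'$ replaces $y$.

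Now suppose that we delete $y_0$ from a crowd, and that $\dist_{L(v)}(y_0,Z)>r$. All distances below are in $G[L(v)]$. Suppose that some $x\in Z$ is within $r$ of two members $y_i,y_j$. Let $z$ be the highest vertex on the two shortest paths, and say that it lies on the path from $y_i$. Then $z\in W(y_i)\cap W(y_j)$, so
\[\dist(y_0,x)\le\dist(y_0,z)+\dist(z,x)=\dist(y_i,z)+\dist(z,x)\le r,\]
a contradiction. So each of the at most $k$ vertices of $Z$ is close to at most one member. One of $y_1,\dots,y_{k+1}$ therefore replaces $y_0$.
\end{proof}

It remains to consider an unaffected vertex $v$. Before the update, the ball of radius $4r$ around $v$ in $G[L[v]]$ contains no vertex of $U$. The update only removes promoted vertices from $L[v]$. So this ball, with its colors and neighborhoods, is unchanged.

By Claim~\ref{cl:basic}(3), the set $X_q(v)$ is unchanged too. So are the types of its members at $L(v)$ and $L[v]$, and their balls of radius $r$. Hence $\Rep_q(v)$ remains representative and the votes of $v$ remain valid. Finally, a list stored at an unpromoted vertex is still at the lowest vertex of its support.

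\subsubsection{Running time}
\begin{claim}\label{cl:size}
The members of $X_q(v)$ have $\poly(\Delta)$ types at $L(v)$, and $|\Rep_q(v)|\le\poly(\Delta)$.
\end{claim}
\begin{proof}
Take one vertex of each type from $X_q(v)\setminus\{v\}$. If there are at least $N(m)$ of them, Claim~\ref{cl:wide} gives a set $S$ of bounded size and $m$ of these vertices that are pairwise more than $4r$ apart in $G-S$. Discard those within $2r$ of $W(v)\setminus S$ in $G-S$. At most $\Delta$ vertices are discarded.

For each remaining vertex $y$, the type at $L(v)\setminus S$ has its support inside $S$. Indeed, any other support vertex would lie in $W(v)$ and within $2r$ of $y$ in $G-S$, by Claim~\ref{cl:basic}(3). Only a bounded number of types have support inside $S$. By monotonicity, the remaining vertices all have different types at $L(v)\setminus S$. Hence $m\le\Delta+O(1)$, which proves the first bound.

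For the second bound, we show that any $\poly(\Delta)$ vertices of $L(v)$ of one type contain a crowd, for a large enough polynomial. Use Claim~\ref{cl:wide} and the pigeonhole principle. They give a set $S$ and $(2\Delta+1)(k+2)$ of the vertices that are pairwise more than $2r$ apart in $G-S$, and that have the same distances up to $r$ to each vertex of $S$ in $G[L(v)]$.

For each $z\in L(v)$, at most one of these vertices is within $r$ of $z$ in $G[L(v)\setminus S]$. Call it the \emph{exception} of $z$. All the others have the same distance to $z$ in $G[L(v)]$, up to $r$. Draw an arc from $y$ to $y'\ne y$ if $y'$ is the exception of a vertex in $W(y)$. The outdegrees are at most $\Delta$, so there is an independent set of size $k+2$. If $z$ lies in $W(y)$ for two of its members $y$, then the exception of $z$ is not a member. So this set is a crowd.
\end{proof}

Let $L$ be an initial segment. Profiles at $L$ can be read from chains of upward steps. A distance $\dist_L(a,b)\le R$ is found by minimizing over the highest vertex $z\in L\cap W(a)\cap W(b)$ of a shortest path. Both take $\poly(\Delta)$ time.

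By Claim~\ref{cl:cand}, a type of rank $q$ at $L$ can then be computed recursively in $\poly(\Delta)$ time, using only the sets $\Rep_{q'}$ with $q'<q$. Those sets are up to date when rank $q$ is refreshed. By Claim~\ref{cl:size}, each vertex stores $\poly(\Delta)$ lists and each pool has size $\poly(\Delta)$. Crowds can be found by trying all $(k+2)$-subsets. So a refresh takes $\poly(\Delta)$ time.

An update affects at most $\Delta|U|$ vertices. By Theorem~\ref{thm:order}, the sizes $|U|$ sum to $O(n+T)$ over $T$ updates. The total time is therefore $(n+T)(c\kappa\lambda)^{O(1)}$.

To answer a query, add the universal vertex to $\bar a$, so that every vertex is within distance one of the tuple. Evaluate $\varphi$ recursively. At each quantifier, try only the $\poly(\Delta)$ candidates of Claim~\ref{cl:cand} for $L=V$. This takes time $(c\kappa\lambda)^{O(1)}$.

On a class of bounded expansion $c$ is a constant, so $(c\kappa\lambda)^{O(1)}=O(\Lambda(n))$. This proves Theorem~\ref{thm:fo}. On a nowhere dense class, take $c=O(n^\delta)$ for a small enough $\delta$. The exponents do not depend on $\delta$, so the bound becomes $O(n^\varepsilon)$.

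\end{document}
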